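\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\SSBM}{\mathrm{SSBM}}
\newcommand{\bbG}{\mathbb G}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ip}[1]{\langle #1\rangle}
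\newcommand{\nf}[1]{\lVert #1\rVert_{\mathrm F}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}

\title{Hardness of Gaussian mixtures implies sharp computational thresholds
in polynomially sparse stochastic block models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish the Kesten--Stigum (KS) threshold of the symmetric stochastic
block model by an average-case reduction, for average degree
$d\ge n^{3/4+\Omega(1)}$ and up to $n^{o(1)}$ communities. The starting problem
is to detect a mixture of Gaussians with a common unknown covariance. Its
conjectured hardness is a statement about exponents and involves no sharp
constant. Under this conjecture, at every fixed signal-to-noise ratio below the
KS threshold, weak recovery needs time $\exp(n^{\Omega(1)})$. So does any
constant-factor improvement on the trivial estimate of the edge probabilities.

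Earlier evidence for the threshold either concerns restricted classes of
algorithms or assumes a low-degree conjecture for the block model itself.
Earlier reductions to planted graph problems lose at least a constant factor in
the signal. We avoid this loss by generating each edge as the exit point of a
random walk, and by drawing the steps of all the walks from the mixture samples
in a way that leaves the noise Gaussian. The construction can be continued for
as long as a certain resolvent stays bounded, and this is the case up to the KS
threshold. The result does not cover graphs of bounded degree.
\end{abstract}

\tableofcontents

\section{Introduction}

The stochastic block model is the standard example of an inference problem that
appears to have a sharp computational threshold. Decelle, Krzakala, Moore and
Zdeborov\'a \cite{DKMZ} predicted that efficient algorithms find its communities
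exactly above the Kesten--Stigum (KS) threshold. The algorithms are now known
\cite{Mas,MNS,AS}. This paper is about the matching lower bound.

\paragraph{Kesten--Stigum threshold in the symmetric model.}
Put $r=k-1$. Fix vectors $s_1,\dots,s_k\in\R^r$ with
$\ip{s_a,s_b}=k\mathbf 1_{a=b}-1$. A uniformly random one has mean $0$ and
covariance $I_r$.

\begin{definition}[Symmetric stochastic block model]
Let $p=d/n$. Draw labels $x_1,\dots,x_n$ independently and uniformly from
$\{s_1,\dots,s_k\}$, and let $K_{ij}=\ip{x_i,x_j}$. In $\SSBM(n,p,\e,k)$ each
pair $ij$ is an edge independently with probability
$\theta^\circ_{ij}=p(1+\e K_{ij}/k)$. The signal-to-noise ratio is
\[
\kappa=\frac{\e^2 d}{k^2(1-p)},
\]
and the KS threshold is $\kappa=1$. For $\e=0$ the model is $\bbG(n,p)$.
\end{definition}

\begin{definition}[Recovery rate \cite{DHSS}]
An algorithm achieves recovery rate $\delta$ if, with probability $\Omega(1)$,
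it outputs a matrix $M\ne0$ with $\ip{M,K}\ge\delta\nf M\nf K$. Weak recovery
means rate $\Omega(1)$.
\end{definition}

For large $k$, exhaustive search achieves weak recovery far below the threshold,
once $\kappa$ is a large multiple of $(\log k)/k$ \cite{BMNN,KTV}.

\paragraph{Evidence from low-degree polynomials.}
Low-degree polynomials fail below the threshold, both for testing
\cite{HS,BBKMW} and for estimation \cite{SW,CMSW}. Ding, Hua, Slot and Steurer
\cite{DHSS} deduced that all algorithms of subexponential running time fail at
recovery, provided that a strengthened low-degree conjecture \cite{MW} holds for
the block model. Li \cite{Li} develops this approach further. In such results
the constant $1$ comes from a calculation with polynomials, and the conjecture
is trusted to carry it over to all algorithms. General forms of the low-degree
conjecture have since been refuted \cite{BHJK,Mao}, though not for block models.

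\paragraph{Evidence from reductions.}
A reduction applies to every algorithm. Reductions from planted clique determine
the exponents in the phase diagrams of many planted problems
\cite{HWX,BBH,BB}, but they do not locate thresholds to within a factor
$1+o(1)$. The authors of \cite{DHSS} regarded a reduction as an unlikely route
to the KS threshold, as none was known for a threshold of this kind.

\begin{question}\label{q:main}
Does the exact KS threshold follow from the hardness of a different problem,
under an assumption that does not itself contain a sharp constant?
\end{question}

\paragraph{Gaussian mixtures with unknown covariance.}
We start from the following instance of non-Gaussian component analysis.

\begin{definition}[Hidden mixture]
For $V\in\R^{m\times r}$ with $V^\top V=I_r$, let
\[
\mathcal M_V=\frac1k\sum_{a=1}^k
\mathcal N\big(\sqrt{0.9}\,Vs_a,\;I_m-0.9\,VV^\top\big).
\]
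To \emph{detect the mixture} is to decide, with error probability $o(1)$,
whether given samples come from $\mathcal N(0,I_m)$ or from $\mathcal M_V$ for
an unknown $V$.
\end{definition}

The two distributions have the same mean and the same covariance. For fixed $k$,
exhaustive search needs only $O(m)$ samples, whereas methods based on third
moments need about $m^{3/2}$.

\begin{conjecture}[Hardness of Gaussian mixtures]\label{conj}
Fix $a\in(1,3/2)$ and $b\in(0,3-2a)$, and let $2\le k\le m^{o(1)}$. No algorithm
detects the mixture from $m^a$ samples in time $\exp(m^b)$.
\end{conjecture}

For two components, a polynomial gap in sample complexity was conjectured by
Davis, D\'iaz and Wang \cite{DDW}. Problems of this type, with one hidden
direction, have lower bounds against statistical queries \cite{DKS},
sum-of-squares \cite{DKPP} and polynomial threshold functions \cite{DKLP}. The
form stated above, with $k$ components and an explicit time bound, is ours. Its
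exponent is the one predicted by the standard low-degree calculation
(Proposition~\ref{prop:ld}). The conjecture is unchanged if the number of
samples is multiplied by $m^{o(1)}$.

\section{Main result}

Throughout, $\kappa\in(0,1)$ is fixed, $\e>0$ is determined by $\kappa$, and
\[
B=(k\log n)^C
\]
for a sufficiently large constant $C=C(\kappa)$.

\subsection{Computational lower bound for weak recovery}

We answer Question~\ref{q:main} for polynomially sparse graphs.

\begin{theorem}[Hardness below the KS threshold]\label{thm:recovery}
Assume Conjecture~\ref{conj}. Fix $\kappa<1$, $\beta\in(3/4,1)$ and
$\gamma<3\beta-2$. Let $n^\beta\le d\le n/2$ and $2\le k\le n^{o(1)}$. Then no
algorithm running in time $\exp(n^\gamma)$ achieves recovery rate $B/\sqrt d$ in
$\SSBM(n,d/n,\e,k)$. In particular, none achieves weak recovery.
\end{theorem}

For fixed $k$ and $\kappa>1$, the top eigenvectors of the centered adjacency
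matrix achieve weak recovery in this range of degrees. This is the spiked matrix
transition together with universality \cite{BvH}. So the threshold is exact. For
$d\ge n^{0.997}$ the theorem excludes rate $n^{-0.49}$ in time $\exp(n^{0.99})$,
which are the rate and running time considered in \cite{DHSS}.

The theorem rests on the following unconditional statement. Neither its
hypothesis nor its conclusion is restricted to $k\le n^{o(1)}$.

\begin{theorem}[The reduction]\label{thm:reduction}
Fix $\kappa<1$. Let $B\sqrt n\le d\le n/2$ and $k\le m\le d/B$. There is a
randomized polynomial-time algorithm $\cR$ that maps $g\in\R^{n\times m}$ to a
graph on $[n]$ or to the symbol $\bot$, with the following properties.
\begin{enumerate}
\item If the rows of $g$ are independent samples from $\mathcal N(0,I_m)$, then
$\Pr[\cR(g)\in S]\le2\,\Pr_{\bbG(n,p)}[S]$ for every set $S$ of graphs.
\item If the rows of $g$ are independent samples from $\mathcal M_V$, then there
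is a random variable $A$, defined jointly with $g$, whose law is within total
variation distance $o(1)$ of $\SSBM(n,p,\e,k)$ and which satisfies
\[
\E_g\,\KL\big(\mathrm{Law}(A\mid g)\,\big\|\,\mathrm{Law}(\cR(g)\mid g)\big)
\le Bn/d .
\]
\end{enumerate}
\end{theorem}

The divergence in part~2 is not small. It is paid for by repetition.

\begin{corollary}[From graph tests to mixture tests]\label{cor:test}
In the setting of Theorem~\ref{thm:reduction}, suppose that a test running in
time $T$ accepts $\SSBM(n,p,\e,k)$ with probability $\Omega(1)$ and accepts
$\bbG(n,p)$ with probability at most $\exp(-Bn/d)$. Then the mixture in
dimension $m$ can be detected from $n\lceil\log n\rceil$ samples in time
$(T+n^{O(1)})\exp(Bn/d)$.
\end{corollary}

Much less than Conjecture~\ref{conj} already gives a sharp threshold. If its
conclusion holds for a single pair $a>1$, $b>0$, then Theorem~\ref{thm:recovery}
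holds for some $\beta<1$ and $\gamma>0$ that do not depend on $\kappa$.

\paragraph{Related work.}
Bandeira, Kunisky and Wein \cite{BKW} turn a vector hidden in a random subspace
into a vector near the top eigenspace of a Gaussian matrix, in order to prove
hardness of certification. This was extended to $k$-cuts in \cite{BBKMW}. Those
reductions are the closest to ours. They have a similar starting problem, but
their planted output is not a block model. Bresler and Harbuzova \cite{BH}
reduce the spiked covariance model to the spiked Wigner model by removing
dependence from the noise, and work at the level of exponents. Hajek, Wu and Xu
\cite{HWX} gave reductions to polynomially sparse planted dense subgraphs, again
at the level of exponents. The low-degree results \cite{DHSS,SW,CMSW} apply to
bounded degree, which ours does not.

\subsection{Computational lower bound for learning}

The constant estimate $p\mathbf 1\mathbf 1^\top$ of the matrix $\theta^\circ$
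has squared error $(1+o(1))\kappa(1-p)(k-1)d$. Below the threshold it cannot be
improved efficiently.

\begin{theorem}[Hardness of learning edge probabilities]\label{thm:learning}
Under the hypotheses of Theorem~\ref{thm:recovery}, for every fixed $\xi>0$, no
algorithm running in time $\exp(n^\gamma)$ outputs $\hat\theta$ such that, with
probability $\Omega(1)$,
\[
\nf{\hat\theta-\theta^\circ}^2\le(1-\xi)\,\kappa(1-p)(k-1)d .
\]
\end{theorem}

Exhaustive search has error $O(d\log k+k^2)$ \cite{KTV}. For $d=o(n)$, letting
$\kappa\to1$ gives a lower bound arbitrarily close to $(k-1)d$. The bound
obtained in \cite{DHSS} from the extended low-degree conjecture is $0.99kd/4$.

\section{Preliminaries}

\paragraph{Notation.}
We write $X\lesssim Y$, or $X=\tilde O(Y)$, if $|X|\le(k\log n)^{C'}Y$ for a
constant $C'$ depending only on $\kappa$. The constant $C$ in $B$ is chosen
after all of these. Hence $\tilde O(\sqrt n/d)$, $\tilde O(d^{-1/2})$ and
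$\tilde O(\sqrt{m/d})$ are $o(1)$. \emph{Bounded} means bounded by a function of
$\kappa$, and \emph{negligible} means $n^{-\omega(1)}$. The operator norm is
$\|\cdot\|$, the entrywise product is $\circ$, and $\varphi$ is the standard
Gaussian density in any dimension. We regard the labels as a matrix
$x\in\R^{n\times r}$. Algorithms may sample Gaussians and do exact real
arithmetic, including matrix square roots.

\subsection{Tools}

A Gaussian law $\rho$ with covariance at most $I$ satisfies the Poincar\'e
inequality $\Var_\rho f\le\E_\rho|\nabla f|^2$. It also satisfies Talagrand's
inequality $W_2^2(\nu,\rho)\le2\,\KL(\nu\|\rho)$ for all $\nu$ \cite{Tal}. We
use the Sudakov--Fernique inequality, and the following special case of the edge
universality theorem of Brailovskaya and van Handel.

\begin{fact}[\cite{BvH}]\label{fact:bvh}
Let $X$ be a symmetric $n\times n$ matrix with independent entries above the
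diagonal and zero diagonal. Suppose that $\Var X_{ij}\le\varsigma^2$ and
$|X_{ij}-\E X_{ij}|\le R$. Let $X^{\mathrm G}$ be the Gaussian matrix with the
same mean and covariance. For all $t\ge0$, with probability at least
$1-ne^{-t}$,
\[
|\lambda_{\max}(X)-\E\lambda_{\max}(X^{\mathrm G})|
\le O\big(\varsigma t^{1/2}+R^{1/3}(n\varsigma^2)^{1/3}t^{2/3}+Rt\big).
\]
\end{fact}

\subsection{Organization}

Section~\ref{sec:tech} explains the ideas. Appendix~\ref{app:red} defines $\cR$
and computes the law of one step. Appendix~\ref{app:target} studies the process
that $\cR$ imitates. Appendix~\ref{app:compare} compares the two and finishes
the proof of Theorem~\ref{thm:reduction}. Appendix~\ref{app:cons} derives the
lower bounds, and Appendix~\ref{app:ld} contains the low-degree calculation for
the mixture.

\section{Techniques}\label{sec:tech}

This section is an informal overview. Put $c=\sqrt{\kappa/n}$. The inner product
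of two samples $g_i,g_j$ has mean proportional to $K_{ij}$ and variance about
$m$. When $m\ll d$ this is far more signal than an edge carries. The difficulty
is that the $n^2$ inner products are strongly dependent, and that we must turn
them into independent sparse bits without losing a constant factor.

\paragraph{Edges as stopped walks.}
Thresholding a Gaussian to get a bit of mean $p$ keeps only a fraction
$O(p\log(1/p))$ of its Fisher information, and loses a constant factor even for
$p=1/2$. Sequential observation, as in Wald's test \cite{Wald} or the Skorokhod
embedding, loses nothing. Run a Brownian motion with drift $cK_{ij}$ until it
leaves the interval
\[
\big(-\sqrt{p/(1-p)},\ \sqrt{(1-p)/p}\big),
\]
and declare an edge if it leaves at the top. The expected duration is $1$, and
the edge probability is $\theta^\circ_{ij}$ to first order. So it is enough to
produce small Gaussian increments with the right drift, on a set of pairs that
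is chosen adaptively. For small $p$ this set is very uneven in time: most of the
signal is carried by about $d$ long walks at each vertex.

\paragraph{Drawing increments from the samples.}
We keep a working copy $w\in\R^{n\times m}$ of the samples. At each step we
rotate $w$ slightly against fresh noise. This gives a new copy $w'$ and a
by-product $\zeta$, which are independent Gaussians under the null. The
increments $y$ are linear measurements of $\zeta$, in directions that depend on
$w'$, topped up with noise. Under the null they are exactly standard Gaussian
and independent of $w'$. This resembles Burke's theorem that the past output of
a stationary queue is independent of its present state \cite{Burke}. The top-up
is possible when the rows of $w'$ at the active neighbors of each vertex are
nearly isotropic. This is where $m\ll d$ is needed.

\paragraph{Where the threshold comes from.}
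Run backwards, the step is linear, so it acts separately on the hidden columns
$wV$. We can therefore follow their law with two explicit matrices $F$ and
$\Sigma$. Here $\Sigma$ is the covariance that the labels would have, given the
walks $Y$, if their prior were Gaussian. It is a martingale under the null and
behaves like a resolvent (compare \cite{vSW}):
\[
\Sigma^{-1}\approx(1+\kappa s)I-cY ,
\]
where $s\le1$ is the average time the walks have run. The largest eigenvalue of
$cY$ is at most $\sqrt\kappa(1+s)$. Hence
$\Sigma^{-1}\succeq(1-\sqrt\kappa)(1-\sqrt\kappa s)I$, up to a small error. For
every $\kappa<1$ the construction runs to the end.

\paragraph{Controlling the error.}
After a step of length $h$, the law of $w'$ differs from its Gaussian
description by a factor $1-he/2$. Here $e$ is an explicit quartic polynomial of
variance $\tilde O(n/d)$. There are $1/h$ steps, so adding these errors in total
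variation gives nothing. Instead we move the law back to the Gaussian by optimal
transport, and hide the move in a little extra noise. This is the shifted
composition rule of Altschuler and Chewi \cite{AC}. The total cost is
$\tilde O(n/d)$ in relative entropy. The conjectured hardness of the mixture at
$m\approx d$ is $\exp(d^3/n^2)$, and $n/d\ll d^3/n^2$ when $d\gg n^{3/4}$.

\section{Conclusion and future directions}

For $d\ge n^{3/4+\Omega(1)}$, the exact KS threshold follows from a polynomial
gap for Gaussian mixtures. We did not reach bounded degree, where the threshold
was first conjectured. Three questions remain.
\begin{itemize}
\item Can the loss $\exp(Bn/d)$ be removed? This would extend the result to
$d\ge n^{2/3+\Omega(1)}$, under an assumption about polynomial time only.
\item Is there a suitable starting problem for smaller $d$? Our method needs
$m\le d$, and Conjecture~\ref{conj} needs $n\le m^{3/2}$, so it cannot go below
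$n^{2/3}$.
\item Does Conjecture~\ref{conj}, for some $a>1$ and $b>0$, follow from a
standard cryptographic assumption?
\end{itemize}

\appendix

\section{The reduction}\label{app:red}

Set
\[
\lambda=\sqrt\kappa,\quad c=\frac{\lambda}{\sqrt n},\quad
\ell_-=\sqrt{\frac p{1-p}},\quad \ell_+=\frac1{\ell_-},\quad
T_0=\frac{\log^2n}{p},\quad b_0=\frac2{(1-\lambda)^2},\quad
\eta=\frac1{40b_0}.
\]
Then $c\ell_+=\e/k$. The step length is $h=n^{-C_1}$ for an integer $C_1$. We
write $O_*(h^a)$ for a quantity of norm at most $n^{C_0}h^a$, where the constant
$C_0$ does not depend on $h$. We choose $C_1$ last, so that every term
$O_*(h^{1/2})$ below is at most $n^{-10}$.

Let $E$ be the set of pairs $i<j$. A vector indexed by $E$ is identified with a
symmetric matrix with zero diagonal. For a matrix $P$, we write $P_i$ for its
$i$th row, as a column vector.

\begin{algorithm}[The map $\cR$]\label{alg}
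Start with $w=g$, $F=\sqrt{0.9}\,I_n$, $\Sigma=I_n$ and $Y=0\in\R^E$. To
\emph{abort} is to output $\bot$. For $t=1,\dots,1/h$ do the following, with
fresh standard Gaussian arrays $Z_1,Z_2,Z_3$.
\begin{enumerate}
\item Abort unless $\frac15I\preceq\Sigma\preceq b_0I$. Put
$\sigma_{ij}^2=2T_0ht\cdot\mathbf 1[-\ell_-<Y_{ij}<\ell_+]$.
\item (Refresh.) Replace $w$ by $\sqrt{1-\eta h}\,w+\sqrt{\eta h}\,Z_1$, and $F$
by $\sqrt{1-\eta h}\,F$. Put $N=\Sigma-FF^\top$.
\item (Rotate.) Put $P=\Sigma F^{-\top}$ and
$H_{ij}=c\sigma_{ij}P_iP_j^\top$ for $i<j$. Put
\[
H(y)=\sum_{f\in E}y_fH_f,\quad D_0=\sum_{f\in E}H_fH_f^\top,\quad
D=D_0+\eta I,\quad \Gamma=(I-hD)^{1/2},
\]
\[
w'=\Gamma w+(hD)^{1/2}Z_2,\qquad \zeta=(hD)^{1/2}w-\Gamma Z_2 .
\]
\item (Measure.) Let $L:\R^E\to\R^{n\times m}$ be the map
$y\mapsto D^{-1/2}H(y)w'$. Abort unless $w'$ lies in
$\cF=\{w':\|L\|\le1,\ \nf{w'}\le n^2\}$. Put
\[
y=L^*\zeta+(I-L^*L)^{1/2}Z_3,
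\]
and abort if $|y|>n^2$.
\item (Update.) Replace $w,F,\Sigma,Y$ by $w'$ and
\[
F'=F(\Gamma+\sqrt h\,H(y)),\quad \Sigma'=F'F'^\top+N',\quad
Y'=Y+\sqrt h\,\sigma\circ y,
\]
where $N'=N+\eta hFF^\top$.
\end{enumerate}
At the end, output the graph with edge set $\{ij:Y_{ij}\ge\ell_+\}$.
\end{algorithm}

The matrix $\Sigma-FF^\top$ starts at $0.1I$. It increases twice in each step,
by at most $\eta hb_0I$ each time. Hence $0.1I\preceq N\preceq0.15I$ and
$FF^\top\succeq0.05I$. So $F^{\pm1}$, $N^{\pm1}$ and $P$ have bounded norm, and
the algorithm is well defined. The \emph{past} at step $t$ is the list of the
earlier vectors $y$. It determines $F$, $\Sigma$, $Y$ and $\sigma$.

\subsection{The law of one step}

\begin{lemma}\label{lem:null}
Fix the past. If $w$ is standard Gaussian, then on the event of no abort the
pair $(w',y)$ has density $\varphi(w')\varphi(y)\mathbf 1[w'\in\cF,\,|y|\le n^2]$.
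\end{lemma}

\begin{proof}
The refresh preserves the standard Gaussian law. The map
$(w,Z_2)\mapsto(w',\zeta)$ is orthogonal, so $w'$ and $\zeta$ are independent
standard Gaussians. Given $w'\in\cF$, the covariance of $y$ is
$L^*L+(I-L^*L)=I$.
\end{proof}

Now fix $V$ and the labels $x$. Let $\gamma_S$ be the density of an $n\times r$
matrix with independent $\mathcal N(0,S)$ columns. For $\Sigma\succ FF^\top$
define the probability density
\[
\rho_{F,\Sigma}(w)=\varphi(w)\,
\frac{\gamma_{\Sigma-FF^\top}(x-FwV)}{\gamma_\Sigma(x)} .
\]
It is the law of a standard Gaussian $w$, conditioned on $FwV$ plus independent
noise of covariance $\Sigma-FF^\top$ being equal to $x$. Under it, $u=wV$ has
mean $F^\top\Sigma^{-1}x$ and independent columns of covariance
$I-F^\top\Sigma^{-1}F$. The part of $w$ orthogonal to $V$ is standard Gaussian
and independent of $u$. Given their labels, $n$ samples from $\mathcal M_V$ have
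exactly the law $\rho_{\sqrt{0.9}I,I}$.

Within a step, $\rho$ denotes this law at the start, and
$\rho'=\rho_{F',\Sigma'}$. The refresh maps $\rho$ exactly to $\rho_{F,\Sigma}$
with the refreshed $F$, as the formulas for the mean and covariance show. From
now on $F$ is the refreshed matrix. The parameters of these Gaussian laws differ
by $O_*(\sqrt h)$.

For a matrix $u$ with $n$ rows, let $\cH(u)$ be the operator
$\Theta\mapsto\sum_f\ip{H_fu,\Theta}H_fu$. For $u\in\R^{n\times r}$ put
\[
\psi=Pu,\quad \Psi_j=\psi_j\psi_j^\top-|P_j|^2I_r,\qquad
\chi=\Sigma N^{-1}(x-Fu),\quad
X_i=\chi_i\chi_i^\top-(\Sigma N^{-1}\Sigma)_{ii}I_r .
\]
Since $FP_i=\Sigma_i$, we have
\begin{equation}\label{eq:Delta}
\Delta(u):=(F\otimes I)\big(\cH(u)-D_0\otimes I\big)(F\otimes I)^\top
=c^2\sum_{i<j}\sigma_{ij}^2\,\Sigma_i\Sigma_i^\top\otimes\Psi_j .
\end{equation}

\begin{lemma}\label{lem:step}
Fix a past that passes the check in line~1, and let $w\sim\rho$. On the event of
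no abort, $(w',y)$ has density
\[
J(w',y)=\varphi(y)\,G(y)\,\rho'(w')\,e^{R}\,\mathbf 1[w'\in\cF,\,|y|\le n^2].
\]
Here $G(y)=\gamma_{\Sigma'}(x)/\gamma_\Sigma(x)$. With $u'=w'V$, the factor
$e^R$ is the ratio of the centered Gaussian densities of covariances
$N'\otimes I-h\Delta(u')$ and $N'\otimes I$, evaluated at $x-F'u'$.
\end{lemma}

\begin{proof}
Let $w$ be the refreshed state. Its density relative to $\varphi$ is
$\gamma_N(x-FwV)/\gamma_\Sigma(x)$. By Lemma~\ref{lem:null}, it suffices to
average this ratio given $(w',y)$, when $w$ is standard Gaussian.

Given $(w',y)$, the array $\zeta$ is then Gaussian with mean $Ly$ and covariance
$I-LL^*$. Also $w=\Gamma w'+(hD)^{1/2}\zeta$. So $w$ is Gaussian with mean
$(\Gamma+\sqrt hH(y))w'$ and covariance $h(D\otimes I-\cH(w'))$. Multiplying on
the right by $V$ gives the same description of $u=wV$, with $u'$ in place of
$w'$. Hence the average of $\gamma_N(x-Fu)$ is the Gaussian density at $x$ with
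mean $F'u'$ and covariance
\[
N\otimes I+h(F\otimes I)(D\otimes I-\cH(u'))(F\otimes I)^\top
=N'\otimes I-h\Delta(u').\qedhere
\]
\end{proof}

\subsection{Expansions}

Write $\tilde y=\sigma\circ y$ and $\Lambda=\Sigma^{-1}$, and let
$W(y)=F(H(y)H(y)^\top-D_0)F^\top$. This matrix has mean zero for standard
Gaussian $y$. Define
\[
e(u)=c^2\sum_{i<j}\sigma_{ij}^2\ip{X_i,\Psi_j}.
\]

\begin{lemma}\label{lem:expand}
Suppose that the past passes line~1, that $|y|\le n^2$, and that $w'\in\cF$.
Then
\begin{align}
\Sigma'-\Sigma&=c\sqrt h\,\Sigma\tilde y\Sigma+hW(y)+O_*(h^{3/2}),
\label{eq:E1}\\
\Lambda'-\Lambda&=-c\sqrt h\,\tilde y+c^2h\,\tilde y\Sigma\tilde y
-h\Lambda W(y)\Lambda+O_*(h^{3/2}),\label{eq:E2}\\
\log G(y)&=c\sqrt h\sum_{i<j}\tilde y_{ij}(K_{ij}-r\Sigma_{ij})
+hQ(y)+O_*(h^{3/2}),\label{eq:E3}\\
R&=-\tfrac h2\,e(u')+O_*(h^{3/2}).\label{eq:E4}
\end{align}
Here $Q$ is a polynomial of degree at most $2$ with coefficients $O_*(1)$.
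\end{lemma}

\begin{proof}
We have $F\Gamma^2F^\top+N'=\Sigma-hFD_0F^\top$ and $\Gamma=I+O_*(h)$. Also
$F(H(y)+H(y)^\top)F^\top=c\Sigma\tilde y\Sigma$. These give \eqref{eq:E1}, and
inverting gives \eqref{eq:E2}. For \eqref{eq:E3}, insert \eqref{eq:E2} in
\[
\log G=-\tfrac12\Tr\,x^\top(\Lambda'-\Lambda)x+\tfrac r2\log\det(\Lambda'\Sigma).
\]
Finally, changing a covariance $S$ by a small $S_1$ changes the Gaussian log
density at $z$ by $\frac12(z^\top S^{-1}S_1S^{-1}z-\Tr\,S^{-1}S_1)$, to first
order. Take $S_1=-h\Delta(u')$ and use \eqref{eq:Delta}. Replacing $F',N'$ by
$F,N$ in the result costs $O_*(h^{3/2})$. This gives \eqref{eq:E4}.
\end{proof}

\section{The target process}\label{app:target}

\subsection{One stopped walk}

Consider one pair. Suppose that at each step $y\sim\mathcal N(\sqrt h\sigma\mu,1)$
and $Y$ increases by $\sqrt h\sigma y$, with $\sigma$ as in line~1. So $Y$ is a
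Gaussian walk with drift $\mu$, stopped when it leaves $(-\ell_-,\ell_+)$. Let
$\tau_t=h\sum_{t'\le t}\sigma_{t'}^2$ be the time it has run after $t$ steps,
and let $\bar\tau_t=\E_0\tau_t$. Always $\sigma^2\le2T_0\lesssim n/d$.

\begin{lemma}\label{lem:walk}
Uniformly in $t$ and in $|\mu|\le2ck$:
\begin{enumerate}
\item $\Pr_0[\mathrm{edge}]=p+O_*(\sqrt h)$ and
$\Pr_\mu[\mathrm{edge}]=p(1+\mu\ell_++\tilde O(1/d))$.
\item $\E_0\sigma_t^2\lesssim1$ and
$\E_\mu\sigma_t^2=(1+\tilde O(d^{-1/2}))\E_0\sigma_t^2$.
\item $\bar\tau_t\le1+o(1)$. After $t$ steps,
$\E_\mu Y=\mu\bar\tau_t(1+\tilde O(d^{-1/2}))$ and
$\Var_\mu Y\le\bar\tau_t+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The interval has squared length at most $2/p$. Without drift, the walk leaves it
with constant probability in each time window of that length. The total time
available is at least $T_0$, so the walk fails to stop only with negligible
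probability. Its overshoot is $O_*(\sqrt h)$, with Gaussian tails. Optional
stopping for $Y$ gives
$\Pr_0[\mathrm{edge}]=\ell_-/(\ell_-+\ell_+)+O_*(\sqrt h)=p+O_*(\sqrt h)$.
Optional stopping for $Y^2-\tau$ gives $\bar\tau_t\le\ell_-\ell_++o(1)=1+o(1)$.

The likelihood ratio of drift $\mu$ against drift $0$ is
$\exp(\mu Y-\mu^2\tau/2)$. We have $|\mu|\ell_+\lesssim d^{-1/2}$ and
$\mu^2T_0\lesssim1/d$. This gives the second claims of parts~1 and~2.

View the driftless walk as a Brownian motion sampled on a grid. Except with
negligible probability, the motion moves by less than $\ell_-$ between grid
points. By the reflection principle, the walk is therefore still running at time
$\tau$ with probability $O(\sqrt{p/\tau})$. A walk that is running at step
$t\ge2$ has run for time at least $T_0h^2t^2/4$. So
$\E_0\sigma_t^2=O(\sqrt{pT_0})=O(\log n)$. For $t=1$ this bound is trivial.

For part~3, $Y-\mu\tau$ is a martingale with second moment $\E_\mu\tau$. By
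part~2, $\E_\mu\tau_t=(1+\tilde O(d^{-1/2}))\bar\tau_t$. Finally
$|\mu\tau|\lesssim\sqrt n/d=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}, part 1]
Apply Lemma~\ref{lem:null} at each step. On the event of no abort, the joint
density of the vectors $y$ is at most that of independent standard Gaussians.
With such vectors the edges are independent, with probability $p+O_*(\sqrt h)$.
The density of this graph relative to $\bbG(n,p)$ is at most $2$.
\end{proof}

\subsection{Good pasts}

The edge probability is continuous in $\mu$, and
$\theta^\circ_{ij}=p(1+cK_{ij}\ell_+)$. By Lemma~\ref{lem:walk} there are drifts
$\mu_{ij}$, depending only on $K_{ij}$, that give edge probability exactly
$\theta^\circ_{ij}$ and satisfy
\begin{equation}\label{eq:mu}
|\mu_{ij}-cK_{ij}|\lesssim\frac1{d\ell_+}\lesssim\frac1{\sqrt{nd}} .
\end{equation}
In the \emph{target process}, each step draws
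$y\sim\mathcal N(\sqrt h\,\sigma\circ\mu,I)$. The matrices $Y,F,\Sigma$ are
updated as in Algorithm~\ref{alg}, the last two for as long as line~1 is passed.
The walks $Y_{ij}$ are independent, and the final graph has exactly the law of
the block model with labels $x$.

Call $x$ \emph{typical} if
$\nf{\sum_{j\in I}(x_jx_j^\top-I_r)}\le k^2\sqrt n\log n$ for every interval
$I\subseteq[n]$. By Hoeffding's inequality, $x$ is typical with probability
$1-o(1)$. Let $\delta\in\R^n$ be the vector $(\Sigma_{jj}-1)_j$. A past is
\emph{good} if the following hold, with the implied factors supplied by
Lemma~\ref{lem:good}.
\begin{itemize}
\item[(G1)] $\sum_j\sigma_{ij}^2\lesssim n$ for all $i$. Consequently
$\sum_j\sigma_{ij}^4\lesssim n^2/d$.
\item[(G2)] $\nf{\sum_{j>i}\sigma_{ij}^2(x_jx_j^\top-I_r)}\lesssim n/\sqrt d$
for all $i$, and likewise for the sums over $j<i$.
\item[(G3)] $|\delta|^2\lesssim n/d$.
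\item[(G4)] $\frac15I\preceq\Sigma\preceq b_0I$.
\end{itemize}

\begin{lemma}\label{lem:good}
For typical $x$, with probability $1-o(1)$ every past of the target process is
good and every step has $|y|\le n^2$.
\end{lemma}

\begin{proof}
The bound on $|y|$ fails with negligible probability. We stop the process if it
does.

\emph{Conditions (G1) and (G2).} The variables $\sigma_{ij}^2$ are independent.
They have size $\tilde O(n/d)$ and mean $\tilde O(1)$. So Bernstein's inequality
puts the sums in (G1) and (G2) within $\tilde O(n/\sqrt d)$ of their means,
except with negligible probability. The mean in (G1) is $\tilde O(n)$. By
Lemma~\ref{lem:walk}(2) and typicality, the mean in (G2) is
$\tilde O(\sqrt n+n/\sqrt d)$. A union bound covers all $i$ and $t$.

Let $t^*$ be the first step whose past is not good. It remains to show that (G3)
and (G4) hold at all steps $t\le t^*$, with probability $1-o(1)$. To do this we
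sum \eqref{eq:E1} and \eqref{eq:E2} over the earlier steps, whose pasts are
good. Consider a term $hf(y)$, with $f$ quadratic and of mean zero under the
standard Gaussian. It has conditional mean $O_*(h^{3/2})$ and conditional second
moment $O_*(h^2)$. By Doob's inequality the partial sums of such terms are
uniformly $O_*(\sqrt h)$, with probability $1-o(1)$. The same holds for the
remainders. We omit both below.

\emph{Condition (G3).} By \eqref{eq:E1}, the increment of $\delta$ is the
diagonal of $c\sqrt h\,\Sigma\tilde y\Sigma$. Its conditional mean has norm at
most
\[
ch\|\Sigma\|^2\nf{\sigma^2\circ\mu}\lesssim h\,n^{-1}\sqrt{n^3/d}=h\sqrt{n/d}.
\]
Its total conditional variance is
\[
4c^2h\sum_{i<i'}\sigma_{ii'}^2\sum_j\Sigma_{ji}^2\Sigma_{ji'}^2
\lesssim c^2h\,\frac nd\sum_j(\Sigma^2)_{jj}^2\lesssim h\,\frac nd .
\]
These bounds use only (G1) and (G4). By Doob's inequality, the maximum of
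$|\delta|^2$ up to $t^*$ has expectation $\tilde O(n/d)$. Markov's inequality
gives (G3), with one more factor $\log n$.

\emph{Condition (G4).} For standard Gaussian $y$,
\[
\E\,\tilde y\Sigma\tilde y
=\diag\Big(\sum_j\sigma_{ij}^2(1+\delta_j)\Big)+\sigma^2\circ\Sigma .
\]
By Cauchy--Schwarz, (G1) and (G3),
$c^2|\sum_j\sigma_{ij}^2\delta_j|\lesssim\sqrt n/d$. Also
$c^2\nf{\sigma^2\circ\Sigma}\lesssim\nf\Sigma/d\lesssim\sqrt n/d$. So after $t$
steps, \eqref{eq:E2} gives
\[
\Lambda=I-cY+c^2\diag\Big(\sum_j\tau_{t,ij}\Big)+o(1)
\]
in operator norm. Write $s=\bar\tau_t$. By Bernstein's inequality and
Lemma~\ref{lem:walk}, $\sum_j\tau_{t,ij}=ns+\tilde O(n/\sqrt d)$ for all $i$ and
$t$. Hence
\begin{equation}\label{eq:res}
\Lambda=(1+\kappa s)I-cY+o(1).
\end{equation}

We now bound the spectrum of $cY$. Its entries are independent, with variance at
most $\varsigma^2=c^2(s+o(1))$. Outside a negligible event they are at most
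$2c\ell_+=O(d^{-1/2})$ in size, and we truncate them there. By \eqref{eq:mu} and
Lemma~\ref{lem:walk}(3), $\E\,cY$ is within $\tilde O(d^{-1/2})$ of
$A_0=c^2s\,xx^\top$ in operator norm. This matrix is positive semidefinite of
rank at most $r$. By typicality its norm is at most $\kappa+o(1)<\lambda$.

Let $X^{\mathrm G}$ be the Gaussian model of $cY$, and let $\xi$ be a standard
Gaussian vector. For unit vectors $v,v'$,
\[
\Var\big(v^\top X^{\mathrm G}v-v'^\top X^{\mathrm G}v'\big)
\le2\varsigma^2\nf{vv^\top-v'v'^\top}^2\le4\varsigma^2|v-v'|^2 .
\]
So the Sudakov--Fernique inequality gives, up to $o(1)$,
\[
\E\lambda_{\max}(X^{\mathrm G})
\le\E\max_{|v|=1}\big(v^\top A_0v+2\varsigma\ip{\xi,v}\big)
\le\lambda+\varsigma^2\,\Tr(\lambda I-A_0)^{-1}=\lambda(1+s)+o(1).
\]
The second inequality completes the square in
$\lambda-v^\top(\lambda I-A_0)v+2\varsigma\ip{\xi,v}$. The same bound holds for
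$-X^{\mathrm G}$. Apply Fact~\ref{fact:bvh} with deviation parameter $\log^2n$,
and take a union bound over the steps. This gives
$\|cY\|\le\lambda(1+s)+o(1)$ at every step. By \eqref{eq:res}, the eigenvalues
of $\Lambda$ lie between
\[
(1-\lambda)(1-\lambda s)-o(1)\ge(1-\lambda)^2-o(1)
\quad\text{and}\quad(1+\lambda)^2+o(1)\le4+o(1).
\]
So (G4) holds.
\end{proof}

\section{Comparison with the target process}\label{app:compare}

In the first two subsections we fix typical labels and a good past.

\subsection{Two Gaussian estimates}

Under $\rho_{F,\Sigma}$, the formulas for the mean and covariance of $u$ show
that $\psi$ and $\chi$ both have mean $x$. Their column covariances are
$PP^\top-\Sigma$ and $\Sigma N^{-1}\Sigma-\Sigma$. Therefore
\begin{equation}\label{eq:means}
\E\Psi_j=\E X_j=x_jx_j^\top-\Sigma_{jj}I_r=(x_jx_j^\top-I_r)-\delta_jI_r .
\end{equation}

\begin{lemma}\label{lem:abort}
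Let $w'$ have a Gaussian law whose mean and covariance are within
$O_*(\sqrt h)$ of those of $\rho_{F,\Sigma}$. Then $\Pr[w'\notin\cF]$ is
negligible. Consequently, a step started from $\rho$ aborts with negligible
probability.
\end{lemma}

\begin{proof}
The bound on $\nf{w'}$ is a Gaussian tail bound. For the bound on $L$, put
\[
S_i=\sum_{j>i}\sigma_{ij}^2\big((Pw')_j(Pw')_j^\top-|P_j|^2I_m\big).
\]
For every $\Theta\in\R^{n\times m}$,
\[
\sum_f\ip{H_fw',\Theta}^2-\ip{\Theta,D_0\Theta}
=c^2\sum_i(P\Theta)_i^\top S_i(P\Theta)_i .
\]
We have $\|L\|\le1$ exactly when the left side is at most $\eta\nf\Theta^2$ for
all $\Theta$. As $P$ has bounded norm, it suffices to show
$c^2\max_i\|S_i\|=o(1)$.

Fix a unit vector $v\in\R^m$. The mean of $v^\top S_iv$ is
\[
\sum_{j>i}\sigma_{ij}^2\big(\ip{x_j,V^\top v}^2-\Sigma_{jj}|V^\top v|^2\big)
+O_*(\sqrt h).
\]
By (G1)--(G3), this is $\tilde O(n/\sqrt d+n^{3/2}/d)$. Up to a constant,
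$v^\top S_iv$ is the squared norm of the Gaussian vector
$(\sigma_{ij}(Pw'v)_j)_{j>i}$. That vector has covariance $\tilde O(n/d)I$ and
expected squared norm $\tilde O(n)$. So $v^\top S_iv$ is within
$\tilde O(n\sqrt{z/d}+nz/d)$ of its mean, with probability $1-2e^{-z}$. Take
$z=10m+\log^2n$, and a union bound over $i$ and over a $\frac14$-net of size
$9^m$. We get $c^2\|S_i\|\lesssim\sqrt{m/d}+\sqrt n/d=o(1)$.

In a step started from $\rho$, the matrix $w'$ has a Gaussian law as in the
statement. On $\cF$ we have $|y|\le\nf\zeta+|Z_3|$, which exceeds $n^2$ with
negligible probability.
\end{proof}

\begin{lemma}\label{lem:var}
Under $\rho_{F,\Sigma}$, $\Var\,e(u)\lesssim n/d$.
\end{lemma}

\begin{proof}
Put $S_i=\sum_{j>i}\sigma_{ij}^2\Psi_j$ and
$S'_j=\sum_{i<j}\sigma_{ij}^2X_i$. The affine maps $u\mapsto\psi$ and
$u\mapsto\chi$ have bounded norm. So the Poincar\'e inequality gives
\[
\Var\,e\lesssim c^4\sum_i\E\big(\nf{S_i}^2|\chi_i|^2+\nf{S'_i}^2|\psi_i|^2\big)
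\lesssim c^4\sum_i\E\big(\nf{S_i}^2+\nf{S'_i}^2\big).
\]
The second step uses Cauchy--Schwarz and the equivalence of moments of Gaussian
polynomials. By the Poincar\'e inequality again, each entry of $S_i$ has
variance $\lesssim\sum_j\sigma_{ij}^4\lesssim n^2/d$. By (G1), a nonnegative
matrix with entries at most $\sigma_{ij}^2$ has norm $\tilde O(n)$. So
\eqref{eq:means}, (G2) and (G3) give
\[
\sum_i\nf{\E S_i}^2\lesssim n\cdot n^2/d+n^2|\delta|^2\lesssim n^3/d .
\]
The same bounds hold for $S'_i$, and $c^4n^3/d\le n/d$.
\end{proof}

\subsection{Local errors}

Let $\pi$ be the law $\mathcal N(\sqrt h\,\sigma\circ\mu,I)$ conditioned on
$|y|\le n^2$. Let $\hat\pi(y)=\int J(w',y)\,dw'$, and put $\omega=\pi/\hat\pi$
on this ball. We set $\omega=0$ when the step aborts. For a step started at $w$,
let $\Omega(w)=\E[\omega(y)\mid w]$. Define the probability densities
\[
\rho^-(w)=\rho(w)\Omega(w),\qquad \rho^+_y(w')=J(w',y)/\hat\pi(y).
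\]
They have the following meaning. Reweight a step started from $\rho$ by
$\omega(y)$. Then $w$ has law $\rho^-$, the vector $y$ has law $\pi$, and $w'$
has law $\rho^+_y$ given $y$.

\begin{lemma}\label{lem:local}
For all $|y|\le n^2$,
\[
\KL(\rho^+_y\|\rho')\lesssim h^2\,\frac nd,\qquad
\E_\pi\log\omega\lesssim h\,\frac nd,\qquad
\KL(\rho^-\|\rho)\lesssim h^2\,\frac nd .
\]
\end{lemma}

\begin{proof}
\emph{First bound.} By \eqref{eq:E4} and Lemma~\ref{lem:abort},
\[
\mathbf 1_{\cF}\,e^R=1-\tfrac h2e(u')+O_*(h^{3/2})\quad\text{in }L^2(\rho').
\]
The mean and variance of the polynomial $e$ under $\rho'$ are within
$O_*(\sqrt h)$ of those under $\rho_{F,\Sigma}$. The density of $\rho_y^+$
relative to $\rho'$ is proportional to $\mathbf 1_\cF e^R$. So the first bound
follows from $\KL\le\chi^2$ and Lemma~\ref{lem:var}.

\emph{Second bound.} The same expansion shows that
$\hat\pi(y)=\varphi(y)G(y)(1+ha_0+O_*(h^{3/2}))$, where $a_0=O_*(1)$ does not
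depend on $y$. With \eqref{eq:E3} this gives
\begin{equation}\label{eq:omega}
\log\omega=\sqrt h\,\ip{\nu,y}+hQ_1(y)+O_*(h^{3/2}),\qquad
\nu_{ij}=\sigma_{ij}(\mu_{ij}-cK_{ij}+cr\Sigma_{ij}).
\end{equation}
Here $Q_1$ has degree at most $2$ and coefficients $O_*(1)$. By \eqref{eq:mu}
and (G1),
\[
|\nu|^2\lesssim\frac{n^2}{nd}+c^2\,\frac nd\,\nf\Sigma^2\lesssim\frac nd .
\]
By Lemma~\ref{lem:abort}, $\E_\pi\omega^{-1}=\int\hat\pi$ is $1$ up to a
negligible error. Also $z+e^{-z}-1\le z^2$ for $|z|\le1$. So, up to a negligible
error,
\[
\E_\pi\log\omega=\E_\pi(\log\omega+\omega^{-1}-1)\le\E_\pi\log^2\omega
\le2h|\nu|^2+O_*(h^2).
\]

\emph{Third bound.} We have $\KL(\rho^-\|\rho)\le\Var_\rho\,\Omega$. By
\eqref{eq:omega}, when there is no abort,
\[
\omega=1+\sqrt h\,\ip{\nu,y}+hQ_2(y)+O_*(h^{3/2}),
\]
with $Q_2$ again of degree at most $2$. Define $y$ on the abort event as well,
using the positive part of $I-L^*L$. By Lemma~\ref{lem:abort}, that event has a
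negligible effect in $L^2$. So we need only the first two conditional moments of
$y$. In the rest of the proof, error terms are in $L^2(\rho)$.

The conditional mean of $y_f$ is that of $\ip{D^{-1/2}H_fw',\zeta}$. Averaging
over $Z_2$ and then over $Z_1$ gives
\[
\E[y_f\mid w]=\sqrt h\,\big(\ip{H_fw,w}-m\,\Tr H_f\big)+O_*(h^{3/2}).
\]
Since $w'=w+O_*(\sqrt h)$ and $\zeta=-Z_2+O_*(\sqrt h)$, we also have
\[
\E[yy^\top\mid w]=\E[L^*\zeta\zeta^\top L+I-L^*L\mid w]+O_*(h)=I+O_*(\sqrt h).
\]
Hence $\Omega(w)=\mathrm{const}+h\ip{H(\nu)w,w}+O_*(h^{3/2})$.

The gradient of $\ip{H(\nu)w,w}$ is $cP^\top(\sigma\circ\nu)Pw$. The matrix $Pw$
has mean $xV^\top+O_*(h)$ and bounded covariance. By Cauchy--Schwarz and (G1),
\[
\nf{(\sigma\circ\nu)x}^2
\le\sum_i\Big(\sum_j\nu_{ij}^2\Big)\Big(\sum_j\sigma_{ij}^2|x_j|^2\Big)
\lesssim n|\nu|^2 .
\]
The centered part of $Pw$ contributes
$O(m\nf{\sigma\circ\nu}^2)\lesssim m(n/d)|\nu|^2\le n|\nu|^2$. The Poincar\'e
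inequality now gives
$\Var\,\Omega\lesssim h^2c^2n|\nu|^2+O_*(h^3)\lesssim h^2n/d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}, part 2}

Condition on $x$. If $x$ is not typical, let $A=\cR(g)$. Otherwise we construct
a \emph{comparison process}, starting from the same $w=g$, and let $A$ be its
output.

Suppose that all pasts so far are good. We maintain that the law of $w$ given
the past is $\rho^+$, where $\rho^+=\rho$ at the first step, and otherwise
$\rho^+$ is the law $\rho^+_y$ of the preceding step. The comparison process
makes two moves.
\begin{enumerate}
\item It draws $w^\circ$ so that, given the past, $(w,w^\circ)$ is an optimal
$W_2$ coupling of $\rho^+$ and $\rho^-$.
\item It performs a step of Algorithm~\ref{alg} started at $w^\circ$, with the
law of the step reweighted by $\omega(y)/\Omega(w^\circ)$.
\end{enumerate}
Then $y$ has law $\pi$ given the past, and the new state has law $\rho_y^+$, as
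required. From the first past that is not good onwards, the comparison process
follows Algorithm~\ref{alg}.

Until that time, the vectors $y$ follow the target process, apart from
conditioning on events whose complements are negligible. By
Lemma~\ref{lem:good}, $A$ is within total variation distance $o(1)$ of the block
model with labels $x$.

It remains to bound the divergence from the true run of $\cR$. We let the true
run also draw $w^\circ$, by the same rule given $w$ and the past, and then
ignore it. Let $w_1$ be the refreshed state, and let $q(w_1\mid w)$ be the
Gaussian density of the refresh. The two processes use the same kernel from
$w_1$ onwards, apart from the reweighting. By the chain rule, a step with a good
past contributes
\[
\E\log\frac{\omega(y)}{\Omega(w^\circ)}
+\E\log\frac{q(w_1\mid w^\circ)}{q(w_1\mid w)} ,
\]
where expectations are under the comparison process, given the past. Other steps
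contribute nothing.

The first term is $\E_\pi\log\omega-\KL(\rho^-\|\rho)\le\E_\pi\log\omega$. It is
also the expected divergence of the reweighted step from the unweighted step
started at $w^\circ$. So the Donsker--Varadhan inequality, applied given $w$ and
$w^\circ$, bounds the second term by the first term plus
\[
\E\log\int\frac{q(w_1\mid w^\circ)^2}{q(w_1\mid w)}\,dw_1
\le\frac{\E\nf{w-w^\circ}^2}{\eta h}=\frac{W_2^2(\rho^+,\rho^-)}{\eta h}.
\]
The law $\rho$ is the law $\rho'$ of the preceding step, and has covariance at
most $I$. By the triangle inequality, Talagrand's inequality and
Lemma~\ref{lem:local},
\[
W_2^2(\rho^+,\rho^-)\le4\,\KL(\rho^+\|\rho)+4\,\KL(\rho^-\|\rho)
\lesssim h^2n/d .
\]
So each step contributes $\tilde O(hn/d)$, and the $1/h$ steps contribute
$\tilde O(n/d)$.

The input has the same law in both processes. So this sum is the expected
divergence between the two runs, given $g$ and $x$. Keeping only the output, and
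averaging over $x$ given $g$, can only decrease it. \qed

\section{Computational lower bounds for recovery and learning}\label{app:cons}

\begin{proof}[Proof of Corollary~\ref{cor:test}]
Let $U$ be the bound on the divergence in Theorem~\ref{thm:reduction}. After
increasing $C$ by $2$, we may assume $Bn/d\ge3U\log n$. Let the test $f$ accept
the block model with probability at least a constant $\alpha$, and put
$f(\bot)=0$. Split the samples into $\lceil\log n\rceil$ batches of size $n$.
For each batch $g$, evaluate $f(\cR(g))$ independently
$\lceil e^{2U\log n}\rceil$ times. Accept if some evaluation accepts.

For Gaussian samples, part~1 of the theorem and a union bound show that we
accept with probability $O(e^{-U\log n}\log n)=o(1)$.

For samples from $\mathcal M_V$, let $a(g)=\Pr[f(A)=1\mid g]$ and
$a'(g)=\Pr[f(\cR(g))=1\mid g]$. Let $\mathrm{kl}(g)$ be the divergence in
part~2. We have $\E\,a\ge\alpha-o(1)$ and $\E\,\mathrm{kl}\le U$. So with
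probability at least $\alpha/5$, both $a(g)\ge\alpha/2$ and
$\mathrm{kl}(g)\le4U/\alpha$. By data processing,
$\mathrm{kl}\ge a\log(1/a')-\log2$. For such a batch, $a'(g)\ge e^{-U\log n}$
when $n$ is large. The batches are independent, so with probability $1-o(1)$ one
of them is of this kind, and then we accept with probability $1-o(1)$.
\end{proof}

The next lemma is a version of the cross-validation argument of \cite{DHSS}. We
hold out pairs instead of edges, which makes the two parts exactly independent
under the null.

\begin{lemma}\label{lem:cv}
Fix $\vartheta\in(0,1)$ and put $\e'=\e/(1-\vartheta)$. Suppose that an
algorithm achieves recovery rate $\delta\ge(k\log n)^3/\sqrt d$ in
$\SSBM(n,p,\e,k)$. Then, with polynomial overhead, there is a test that accepts
$\SSBM(n,p,\e',k)$ with probability $\Omega(1)$ and accepts $\bbG(n,p)$ with
probability $\exp(-\Omega(\delta^2n))$.
\end{lemma}

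\begin{proof}
Given an adjacency matrix $A$, hold out each pair independently with probability
$\vartheta$. Form $A'$ by replacing the held-out entries with fresh
Bernoulli$(p)$ variables. This maps $\SSBM(n,p,\e',k)$ to $\SSBM(n,p,\e,k)$. Run
the algorithm on $A'$ and scale its output to $\nf M=n$. Set to zero the
diagonal and all entries larger than $4k/\delta$ in size. For $i<j$ put
$M'_{ij}=M_{ij}+M_{ji}$. Then $\sum M'^2_{ij}\le2n^2$, $\sum|M'_{ij}|\le n^2$
and $|M'_{ij}|\le8k/\delta$. The test accepts if
\[
S:=\sum_{ij\text{ held out}}M'_{ij}(A_{ij}-p)\ \ge\
\frac{s_0}2,\qquad s_0=\frac{\vartheta\delta\e dn}{3k}\asymp\delta n\sqrt d .
\]

Under $\bbG(n,p)$, given $A'$ and $M$, the summands are independent and
centered, with total variance at most $2dn$. Bernstein's inequality gives
acceptance probability $\exp(-\Omega(\delta^2n))$, since $k\le\sqrt d$.

Under the block model, suppose that the algorithm succeeds. We have
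$\nf K\ge n$, so $\ip{M,K}\ge\delta n^2$ before the truncation. The truncation
costs at most $\delta n^2/4+kn^{3/2}$. Hence
$\sum M'_{ij}K_{ij}\ge\delta n^2/2$. Given $x$, $A'$ and $M$, the pairs are
independent. Each is held out with probability $\vartheta(1+O(\e))$, and in that
case $A_{ij}-p$ has mean $p\e'K_{ij}/k$. Since $\e k\le k^2/\sqrt d=o(\delta)$,
the conditional mean of $S$ is at least
\[
\frac{\vartheta p\e'}k\Big(\frac{\delta n^2}2-O(\e kn^2)\Big)\ge s_0 .
\]
The conditional variance is $O(dn)=o(s_0^2)$. So the test accepts with
conditional probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recovery}]
Choose $\vartheta$ with $\kappa'=\kappa/(1-\vartheta)^2<1$. Let $C\ge3$ be at
least the constant of Corollary~\ref{cor:test} for $\kappa'$. An algorithm with
recovery rate $B/\sqrt d$ gives, by Lemma~\ref{lem:cv}, a test to which that
corollary applies.

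Choose $\beta'\in(3/4,\beta)$ with $\gamma<3\beta'-2$, and put
$m=\lfloor n^{\beta'}\rfloor$. Then $k\le m\le d/B$ and $d\ge B\sqrt n$. We
detect the mixture from $m^{1/\beta'+o(1)}$ samples, in time
\[
\exp\big(O(n^\gamma+n^{1-\beta+o(1)})\big).
\]
Since $1-\beta<1/4<3\beta'-2$, this time is at most $\exp(m^b)$ for some
$b<3-2/\beta'$. This contradicts Conjecture~\ref{conj}, with $a$ slightly larger
than $1/\beta'$.

Suppose instead that the conjecture is known for only one pair $(a,b)$. The same
argument works with $1/a<\beta'<\beta<1$ and $\gamma>0$, provided that
$\max(\gamma,1-\beta)<b\beta'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learning}]
Put $M=\hat\theta-p\mathbf 1\mathbf 1^\top$ and $M^\circ=p\e K/k$. We have
$\nf K^2\ge(\Tr K)^2/r=n^2r$, so $\nf{M^\circ}^2\ge\kappa(1-p)(k-1)d$. The
stated error bound therefore implies
$\nf{M-M^\circ}^2\le(1-\xi)\nf{M^\circ}^2$. Then $M\ne0$, and
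\[
2\ip{M,M^\circ}\ge\nf M^2+\xi\nf{M^\circ}^2\ge2\sqrt\xi\,\nf M\nf{M^\circ}.
\]
This is weak recovery, which Theorem~\ref{thm:recovery} excludes.
\end{proof}

\section{Low-degree evidence for the hardness of the mixture}\label{app:ld}

The following standard calculation explains the exponent in
Conjecture~\ref{conj}. It is not used in the proofs above.

\begin{proposition}\label{prop:ld}
There is an absolute constant $C'$ with the following property. Let $V$ be
uniformly random, and let $\mathcal L$ be the likelihood ratio of $n\ge m$
samples from $\mathcal M_V$ against Gaussian samples. If
$j_0\le m^3/(k^{C'}n^2)$, then the projection of $\mathcal L$ onto polynomials
of degree at most $j_0$ has squared norm at most $2$.
\end{proposition}

\begin{proof}
Let $\mathcal L_V^{(i)}$ be the Hermite component of degree $i$ of the
likelihood ratio of one sample. It vanishes for $i=1,2$. A normalized Hermite
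polynomial of degree $i$ is at most $(2+2|z|)^i$ at $z$, and there are at most
$k^i$ Hermite polynomials of degree $i$ in $r$ variables. So
$\|\mathcal L^{(i)}_V\|^2\le k^{O(i)}$, and
\[
|\ip{\mathcal L_V^{(i)},\mathcal L_{V'}^{(i)}}|
\le\big(k^{O(1)}\|V^\top V'\|\big)^i .
\]
The squared norm of the degree-$j$ component of $\mathcal L$ is the coefficient
of $z^j$ in
$\E_{V,V'}(\sum_iz^i\ip{\mathcal L_V^{(i)},\mathcal L_{V'}^{(i)}})^n$, where $V$
and $V'$ are independent. Each contributing term involves at most $j/3$ samples.
So there are at most $2^j(3en/j)^{j/3}$ such terms. Also
$\E\|V^\top V'\|^j\le(k^{O(1)}j/m)^{j/2}$. The squared norm is therefore at most
$(k^{O(1)}n^2j/m^3)^{j/6}$. For $1\le j\le j_0$ and large $C'$, this is at most
$2^{-j}$.
\end{proof}

\end{document}
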